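\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[a4paper,margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\calH}{\mathcal H}
\newcommand{\calS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\diver}{div}

\begin{document}
\title{Curvature measures of collapsing manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let closed Riemannian $n$-manifolds with a common lower bound on sectional curvature collapse to an arbitrary Alexandrov space $X$. We prove that their scalar curvature measures converge to $4\pi F\mathcal H^{n-2}$, where $F(x)$ is the limiting Euler characteristic of small balls over $x\in X$. This settles the remaining cases of the Alesker--Petrunin conjecture on limits of total scalar curvature. More generally, the $k$th Lipschitz--Killing measures converge to $F\mathcal H^k$ whenever the support of $F$ is $\mathcal H^{k+2}$-null, provided that $n-k=4$, or that $n-k$ is positive and even and the curvature operators are bounded below. The proof follows the individual summands of the Lipschitz--Killing curvatures, in the sense of Fu and Wannerer, along flags of level sets.
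\end{abstract}
\maketitle

\section{Introduction}

Weyl's tube formula attaches to a closed Riemannian $n$-manifold $M$ signed measures $\Lambda_k(M)$, whose total masses $V_k(M)$ are the intrinsic volumes of $M$. They vanish if $n-k$ is odd. Among the others are the volume $V_n$, the Euler characteristic $V_0$, and $V_{n-2}=\frac1{4\pi}\int\scal$. They are not continuous under Gromov--Hausdorff convergence with sectional curvature bounded below: small round spheres and small flat tori both converge to a point.

In a joint project with Petrunin, Alesker \cite[Section 4]{Al} proposed a description of this discontinuity. Suppose that $M_i\to X$. By a theorem of Petrunin stated there, after passing to a subsequence the limit
\begin{equation}\label{eq:F}
F(x)=\lim_{i\to\infty}\chi(B(x_i,t)),\qquad x_i\to x,\quad 0<t<t_0(x),
\end{equation}
exists for every $x\in X$ and does not depend on $t$ or on the $x_i$. Moreover $F$ is constant on each of the finitely many strata $\Sigma$ into which $X$ is divided by its extremal subsets. The conjecture is that
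\begin{equation}\label{eq:conj}
\lim_{i\to\infty}V_k(M_i)=\sum_\Sigma F(\Sigma)V_k(\Sigma)
\end{equation}
for numbers $V_k(\Sigma)$ that depend only on $X$. These should vanish for $k>\dim\Sigma$ and equal the Hausdorff measure $\calH^k(\Sigma)$ for $k=\dim\Sigma$.

The case $k=n$ is the volume convergence theorem of \cite{BGP}, and Fujioka \cite{Fuj} proved the case $k=0$. Alesker \cite{Al2} verified the formula when the fibres of a fixed Riemannian submersion are shrunk. For the total scalar curvature, Petrunin's bound \cite{Pe} gives the conjecture if $\dim X\le n-3$, and Lebedeva and Petrunin \cite{LP} proved it if $\dim X=n$. This leaves $\dim X=n-2$ and $\dim X=n-1$, the two cases in which curvature can survive a collapse. The predicted limits for these cases are written out in \cite{Al}. For recent work on bounds for the scalar curvature integral see \cite{GLL,Li,Xu}.

We prove both cases, for arbitrary $X$ and at the level of measures (Theorem \ref{thm:scal}): in every collapsing sequence,
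$$
\scal\cdot\vol_{M_i}\rightharpoonup4\pi F\,\calH^{n-2}.
$$
Thus \eqref{eq:conj} holds for the total scalar curvature in all dimensions. This is the first instance of our main result, Theorem \ref{thm:main}, according to which $\Lambda_k(M_i)\rightharpoonup F\calH^k$ as soon as the support of $F$ is $\calH^{k+2}$-null, whatever the dimension of $X$. For $n-k\le4$ a lower bound on sectional curvature suffices, while for $n-k\ge6$ we assume a lower bound on the curvature operator. We do not prove \eqref{eq:conj} for smaller $k$, where the curvature of the strata themselves must enter.

The method starts from the idea of Fu and Wannerer \cite{FW} that the summands of the Lipschitz--Killing curvatures should be treated as objects in their own right. These monomials in curvature and connection forms are stable under passage to submanifolds, and their exterior derivatives telescope with universal coefficients. Under our hypotheses a shift makes each monomial nonnegative, so that an identity for their sum controls every one of them. We follow the monomials down flags of level sets, until the Chern--Gauss--Bonnet theorem expresses their sum as an Euler characteristic. The outcome is a vanishing theorem (Lemma \ref{lem:vanish}): curvature accumulates only where $F$ forces it to. The density of what remains is then evaluated on the products $\RR^k\times\text{cone}$.

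Section \ref{sect:main} derives the main theorem from this lemma and from an a priori bound (Lemma \ref{lem:bound}). Both are proved in Section \ref{sect:lemmas}, and Section \ref{sect:scal} treats scalar curvature. The induction over level sets of strainer maps is due to Petrunin \cite{Pe}; see also \cite{Li}. The covering by annuli rests on Gromov's critical point argument \cite{Gr} and is close to Yamaguchi's essential coverings \cite{Ya}. The final blow-up has a noncollapsed precedent in the treatment of codimension two singularities in \cite{LP}. Positivity of the Gauss--Bonnet summands under a curvature operator bound is classical; cf.\ \cite{GLL}.

\section{Preliminaries}

We fix integers $j\ge1$ and $k\ge0$ and put $n=k+2j$. Throughout, $M$ and $M_i$ are closed connected Riemannian $n$-manifolds such that
\begin{equation}\label{eq:hyp}
\sec\ge-1,\quad\text{and either $j\le2$ or the curvature operator is $\ge-1$.}
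\end{equation}
The positive constants $c,C$, and those implicit in $O(\cdot)$, depend only on $n$ unless indicated otherwise.

\subsection{Double forms}
A double form of type $(p,p')$ on a euclidean space $V$ is an element of $\bigwedge^pV^*\otimes\bigwedge^{p'}V^*$. Double forms are multiplied factor by factor, and those of type $(p,p)$ commute. For a form $A$ of type $(p,p)$ and a subspace $E$, put $\tr_EA=\sum_{|I|=p}A(e_I,e_I)$, where $(e_a)$ is an orthonormal basis of $E$. The metric $g$ has type $(1,1)$, and $\tr_E(Ag)=(\dim E-p)\tr_EA$. The curvature tensor $R$ has type $(2,2)$ and equals $g^2/2$ on the unit sphere. For a Riemannian manifold $N$ of dimension $m$,
$$
\Lambda_{m-2e}(N)=\frac{\tr R^e}{(2\pi)^e\,e!}\,\vol_N .
$$

Call $A$ \emph{nonnegative} if $A(\xi,\xi)\ge0$ for every simple $p$-vector $\xi$. In that case $A(\xi,\xi)\le|\xi|^2\tr A$ for all such $\xi$. Since $(A\cdot\alpha\otimes\alpha)(\xi,\xi)=A(\iota_\alpha\xi,\iota_\alpha\xi)$, multiplication by a positive semidefinite bilinear form preserves nonnegativity.

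On $M$ put $S=R+g^2/2$. By \eqref{eq:hyp}, \emph{the forms $S^p$, $p\le j$, are nonnegative}. For $p=2$ this is Milnor's theorem that an algebraic curvature tensor on $\RR^4$ with nonnegative sectional curvature has nonnegative Pfaffian \cite{Ch55}. If the curvature operator is $\ge-1$, then $S$ is a sum of terms $\omega\otimes\omega$, and hence so are its powers.

Given a subspace $E\subset T_xM$, a bilinear form $K\ge0$ on $E$, and $0<r\le1$, define
\begin{equation}\label{eq:m}
m_d=\sum_{2p\le d}\tr_E(S^pK^{d-2p}),\qquad \bar m_d=\sum_{e=0}^dr^{e-d}m_e,\qquad 0\le d\le2j,
\end{equation}
and $\bar m_{-1}=0$. These numbers are nonnegative and increase with $K$. A symmetric bilinear form $Q$ on $E$ is \emph{controlled} if $\pm Q\le C(K+g/r)$.

\begin{lemma}\label{lem:control}
Let $d\le2j$, and let $A=R^pQ_1\cdots Q_{d-2p}$ with controlled $Q_a$. Then for every subspace $E'\subset E$ and all covectors $\alpha,\beta$,
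$$
|\tr_{E'}A|\le C\bar m_d,\qquad|\tr_{E'}((\alpha\otimes\beta)A)|\le C|\alpha||\beta|\,\bar m_d .
$$
The same holds with $S$ in place of $R$, and for traces with respect to any inner product between $g$ and $2g$.
\end{lemma}

\begin{proof}
Write $R=S-g^2/2$, and write each $Q_a$ as a difference of two positive semidefinite forms with sum $C(K+g/r)$. Then $A$ is a bounded linear combination of nonnegative forms whose traces over $E$ are at most $C\bar m_d$. This gives the first bound. In the second only the symmetric part of $\alpha\otimes\beta$ contributes, and this lies between $\pm|\alpha||\beta|g$.
\end{proof}

\subsection{Divergence identities}
Let $N$ be any Riemannian $m$-manifold. We regard double forms on $N$ as differential forms with values in $\bigwedge T^*N$, with exterior covariant derivative $D$. Then $DR=Dg=0$. Applying $D$ to $\varphi\,(1\otimes du)R^eg^{m-2e-1}$, where $\varphi$ is Lipschitz with compact support and $2e<m$, we get
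\begin{equation}\label{eq:parts}
\int_N\varphi\tr(R^e\Hess u)=-\int_N\tr((d\varphi\otimes du)R^e).
\end{equation}
The next identity is the telescoping computation of \cite[Section 4.1]{FW}, which goes back to Chern \cite{Ch45}. We write it with double forms, as in \cite{BFSW}.

\begin{lemma}\label{lem:sweep}
Let $2e\le m$, and let $\rho$ be a function on $N$ without critical points. Put $\nu=d\rho/|d\rho|$, $H=\Hess\rho/|d\rho|$ and $L=\ker\nu$. There are constants $a_p,b_p$ depending only on $m,e$, with $a_e=1$, such that
$$
\tr R^e=\sum_{p\le e}a_p\tr_L(R^pH^{2e-2p})+\diver Y,
$$
where the vector field $Y$ is defined by $\alpha(Y)=\sum_{p<e}b_p\tr((\alpha\otimes\nu)R^pH^{2e-2p-1})$.
\end{lemma}

\begin{proof}
Let $\iota$ be contraction of the second factor with the unit normal to $L$. The derivation $P=(1\otimes\nu)\iota$ is the identity on forms of type $(m,m)$. For $W=D(1\otimes\nu)$ we have
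$$
DW=\pm\iota R,\qquad PW=0,\qquad Pg=\nu\otimes\nu,\qquad(1\otimes\nu)W=(1\otimes\nu)H.
$$
With $s=m-2e$, put
\begin{align*}
A_p&=R^pW^{2e-2p}g^s,&\Phi_p&=(1\otimes\nu)R^pW^{2e-2p-1}g^s,\\
\Psi_p&=(PR)R^{p-1}W^{2e-2p}g^s,&\Theta_p&=s(\nu\otimes\nu)R^pH^{2e-2p}g^{s-1}.
\end{align*}
Then $A_p=PA_p=p\Psi_p+\Theta_p$ and $D\Phi_p=A_p\pm(2e-2p-1)\Psi_{p+1}$. Hence
$$
A_0=\Theta_0,\qquad A_{p+1}=\Theta_{p+1}\mp\frac{p+1}{2e-2p-1}(A_p-D\Phi_p).
$$
As densities, $A_e=s!\tr R^e$ and $\Theta_p=s!\tr_L(R^pH^{2e-2p})$. The lemma follows by iteration.
\end{proof}

In the same notation, the Chern--Gauss--Bonnet theorem \cite{Ch45} for a compact domain $G=\{\rho\le t\}$ of dimension $m=2e$ states that
\begin{equation}\label{eq:GB}
\chi(G)=\int_Gd\Lambda_0(N)+\sum_{p<e}b'_p\int_{\partial G}\tr_L(R^pH^{2e-2p-1})
\end{equation}
with universal constants $b'_p$.

\subsection{Distance functions}
Write $d_q(x)=|qx|$. An \emph{$\eps$-smoothing} of $d_q$ is a function $\rho$ on $B(q,1)\subset M$, smooth away from $q$, with
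$$
|\rho-d_q|\le\eps d_q,\qquad\Hess\rho\le2g/d_q .
$$
Such functions exist for every $\eps>0$. Indeed $\Hess d_q\le(\coth d_q)g$ in the support sense, and by Greene and Wu \cite[Section 2]{GW} a strict upper Hessian bound can be preserved under smooth approximation in the fine $C^0$ topology. We note also that if $\Hess u\le\kappa g$ along a unit speed geodesic $\gamma:[0,\tau]\to M$, then
\begin{equation}\label{eq:slope}
du(\gamma'(0))\ge\frac{u(\gamma(\tau))-u(\gamma(0))}\tau-\frac{\kappa\tau}2 .
\end{equation}

A point $x\ne q$ is \emph{$\eps$-regular for $q$} if there is a point $z$ with $|xz|=|qx|$ and $|qz|\ge(2-\eps)|qx|$. Otherwise it is \emph{critical}.

\begin{lemma}\label{lem:cover}
Let $A\subset M$ have diameter at most $s_0\le\frac1{20}$. There are at most $C(n,\eps)$ triples $(q,a,s)$, with $q\in A$, $a\ge0$ and $0<s\le s_0$, such that all points with $a<d_q\le4s$ are $\eps$-regular for $q$, and $A$ is covered by the points $q$ and the annuli $\{4a<d_q\le s\}$.
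\end{lemma}

\begin{proof}
Let $|qx|=t\le1$ and $|qw|=2t$, and let $\alpha$ be the angle at $q$ between minimal geodesics to $x$ and $w$. By Toponogov's theorem $t\le|xw|\le t+2\alpha t$. The point $z$ at distance $t$ from $x$ on a minimal geodesic to $w$ therefore has $|qz|\ge(2-2\alpha)t$. So if $x$ is critical, then $\alpha>\eps/2$. It follows that a sequence of critical points for $q$ in $B(q,1)$, whose distances from $q$ decrease by a factor at least $2$ at each step, has at most $C(n,\eps)$ terms.

Given a nonempty set $A$ of diameter at most $s$, and $q\in A$, let $a(q)$ be the supremum of $|qx|$ over the critical points $x$ with $|qx|\le4s$, or $0$ if there are none. The nonzero values of $a$ are at least half the injectivity radius of $M$. Hence we can choose $q$ with $a:=a(q)\le2\inf_Aa(\cdot)$. Record the triple $(q,a,s)$. If $a=0$, stop. Otherwise use the Bishop--Gromov inequality to divide $A\cap\{d_q\le4a\}$ into at most $C$ nonempty sets of diameter at most $s'=a/100$, and repeat the construction for each of them.

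Every point of $A$ has a critical point at a distance in $(a/4,4s]$, while $4s'<a/8$. Thus a point that survives $\ell$ steps has a sequence of $\ell$ critical points as in the first paragraph. The process therefore ends after at most $C(n,\eps)$ steps.
\end{proof}

\subsection{Limit spaces}\label{sect:limit}
Let $M_i\to X$, with $X$ compact. As in \cite{Al} we fix metrics on $M_i\sqcup X$ realizing the convergence, so that convergence of points, functions and measures makes sense. We use the following facts.

\begin{enumerate}
\item[(a)] The rescalings of $X$ at any point $q$ converge to the tangent cone $T_qX$ \cite{BGP}. Radial geodesics in a cone extend indefinitely. Hence for each $\eps>0$ there is $b>0$ with this property: if $q_i\to q$ and $0<a<b$, then for large $i$ all points with $a\le d_{q_i}\le b$ are $\eps$-regular for $q_i$.
\item[(b)] The set $\calS^l$ of points whose tangent cone does not split off $\RR^{l+1}$ is countably $l$-rectifiable \cite{LN}. We put $\calS^{-1}=\emptyset$.
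\item[(c)] If $\mu=\vartheta\calH^k|_A$ is a finite measure on a countably $k$-rectifiable subset $A$ of a metric space, then $\mu(B(x,r))/\omega_kr^k\to\vartheta(x)$ as $r\to0$ for $\calH^k$-almost every $x\in A$ \cite[Theorem 5.4]{AK}. Here $\omega_k$ is the volume of the unit ball of $\RR^k$.
\item[(d)] If $\calH^s(A)=0$ for an integer $s\ge1$, then almost every level set of a Lipschitz function on $A$ is $\calH^{s-1}$-null \cite[2.10.25]{Fed}. For $s\le0$ we take ``$\calH^s$-null'' to mean empty.
\end{enumerate}

\section{Limits of curvature measures}\label{sect:main}

\subsection{The main theorem}
As in the conjecture, we assume that a subsequence has been chosen for which \eqref{eq:F} exists. The constancy of $F$ on strata is not needed in this section or the next.

\begin{theorem}\label{thm:main}
Let $M_i\to X$ satisfy \eqref{eq:hyp}. Suppose that $F$ vanishes outside a closed set $Z\subset X$ with $\calH^{k+2}(Z)=0$. Then $F$ is $\calH^k$-integrable and almost everywhere nonnegative, and
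$$
\Lambda_k(M_i)\rightharpoonup F\,\calH^k .
$$
In particular $V_k(M_i)\to\int_XF\,d\calH^k$.
\end{theorem}

The hypothesis on $F$ is automatic if $\dim X\le k+1$.

\subsection{Systems and their leaves}
We use a smooth version of strainer maps.

\begin{definition}
An \emph{$(l,\eta)$-system} on $B(o,r)\subset M$, $r\le1$, consists of smooth functions $f_0=0,f_1,\dots,f_l$ and $h_0,\dots,h_l$ on this ball such that
\begin{gather*}
\Hess f_a\le\eta g/r,\quad\Hess h_a\le\eta g/r,\quad|\nabla f_a+\nabla h_a|\le\eta\qquad(0\le a\le l),\\
|\langle\nabla f_a,\nabla f_b\rangle-\delta_{ab}|\le\eta\qquad(1\le a,b\le l).
\end{gather*}
Its \emph{leaves} are the level sets of $f=(f_1,\dots,f_l)$.
\end{definition}

Fix a sufficiently small $\delta_0=\delta_0(n)>0$, and put $\delta_{l+1}=\delta_l^{1/3}$ and $\eps_l=\delta_l^4$. An \emph{$l$-system} is an $(l,\delta_l)$-system. Since $\delta_{n+1}$ is small, there are no $(n+1)$-systems. The restriction of a system to a smaller ball is again a system.

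In the next two lemmas we are given an $l$-system on $B(o,r)$ and a point $q\in B(o,r/2)$. We write $\delta=\delta_l$ and $\eps=\eps_l$, and let $\rho$ be an $\eps$-smoothing of $d_q$.

\begin{lemma}\label{lem:extend}
Let $x$ be $\eps$-regular for $q$, with $t=|qx|\le r/10$. On $B(x,\eps t)$ we have
\begin{equation}\label{eq:grad}
\nabla\rho=-v+O(\delta),\qquad\langle\nabla\rho,\nabla f_a\rangle=\frac{f_a-f_a(q)}{d_q}+O(\delta),
\end{equation}
where $v$ is the initial vector of any minimal geodesic to $q$. If moreover $|f(x)-f(q)|\le\sqrt\delta\,t$, then the system extends to an $(l+1)$-system on $B(x,\eps t)$ with $f_{l+1}=\rho$.
\end{lemma}

\begin{proof}
Take $z$ as in the definition of regularity, and let $h$ be an $\eps$-smoothing of $d_z$. On $B(x,t/4)$ the Hessians of $\rho$ and $h$ are at most $3g/t$. The excess $d_q+d_z-|qz|$ is nonnegative, and at most $3\eps t$ on $B(x,\eps t)$.

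At a point of the latter ball apply \eqref{eq:slope} with $\tau=\delta^2t$. Applied to $\rho+h$ and to $h$, in all directions, it gives $|\nabla\rho+\nabla h|\le C\delta^2$ and $|\nabla h|\le1+C\delta^2$. Along the geodesic $\gamma$ to $q$, the function $d_z$ increases by at least $\tau-3\eps t$ in time $\tau$. So $dh(v)\ge1-C\delta^2$. Thus $|\nabla h-v|\le C\delta$, which proves the first formula.

Along $\gamma$ the derivatives of $f_a$ and of $h_a$ increase by at most $\delta$, and their sum has absolute value at most $\delta$. Hence $(f_a\circ\gamma)'$ stays within $3\delta$ of $df_a(v)$. Integrating along $\gamma$ gives the second formula. For the last assertion take $h_{l+1}=h$, noting that $C\sqrt\delta\le\delta_{l+1}$ and $3/t\le\delta_{l+1}/(\eps t)$.
\end{proof}

\begin{lemma}\label{lem:top}
Let $t\le r/20$, and suppose that all points with $t/2\le d_q\le2t$ are $\eps$-regular for $q$. If $|y-f(q)|\le\frac12\sqrt\delta\,t$, then $\{f=y,\ \rho\le t\}$ is a compact manifold with boundary, homotopy equivalent to $B(q,t)$.
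\end{lemma}

\begin{proof}
We may assume $f(q)=0$. Put $G=\{\rho\le t\}$. By \eqref{eq:grad}, both $\rho$ and $d_q$ strictly decrease along $-\nabla\rho$ in the annulus. So $G$ and $B(q,t)$ both deformation retract onto $\{\rho\le3t/4\}$.

Let $\Delta\subset\RR^l$ be the closed ball of radius $\frac12\sqrt\delta\,t$ about $0$, and let $V=-\sum f_a\nabla f_a$. Then $V|f|^2\le-|f|^2$. At points of $\partial G$ where $|f|\ge\frac12\sqrt\delta\,t$,
$$
d\rho(V)=-|f|^2/d_q+O(\delta|f|)<0 .
$$
Thus the flow of $V$ deformation retracts $G$ onto $G\cap f^{-1}(\Delta)$. By Lemma \ref{lem:extend}, $(f,\rho)$ is a submersion along $\partial G\cap f^{-1}(\Delta)$. By Ehresmann's theorem, $f:G\cap f^{-1}(\Delta)\to\Delta$ is therefore a trivial bundle of compact manifolds with boundary.
\end{proof}

\begin{lemma}\label{lem:split}
For every $\eta>0$ there is $\eta'>0$ with the following property. Suppose that $r\le\eta'$, and that the ball of radius $1/\eta'$ about $o$ in $r^{-1}M$ is $\eta'$-close, in the pointed Gromov--Hausdorff sense, to the corresponding ball about $(0,w)$ in a product $\RR^l\times Y$. Then $B(o,r)$ carries an $(l,\eta)$-system such that $f(o)=0$ and $f/r$ is $\eta$-close to the projection to $\RR^l$.
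\end{lemma}

\begin{proof}
Let $f_a,h_a$ be close smoothings of the distances from points corresponding to $(\mp Te_a,w)$, minus their values at $o$. Put $h_0=0$. We write $o(1)$ for quantities that tend to zero as first $\eta'\to0$ and then $T\to\infty$.

On $B(o,3r)$ the Hessians of these functions are at most $o(1)g/r$, and $f_a/r$ and $-h_a/r$ are $o(1)$-close to the $a$th coordinate. Apply \eqref{eq:slope} with $\tau=r$ to $u=\sum(\lambda_af_a+\lambda_a'h_a)$, where $0\le\lambda_a,\lambda'_a\le1$. This gives $|\nabla u|\le|\lambda-\lambda'|+o(1)$ on $B(o,r)$. Hence $\nabla f_a+\nabla h_a=o(1)$, and the Gram matrix of the $\nabla f_a$ is at most $I+o(1)$. Applying \eqref{eq:slope} along a minimal geodesic to a point corresponding to the translate by $e_a$, we get $|\nabla f_a|\ge1-o(1)$. So the Gram matrix is $I+o(1)$.
\end{proof}

\subsection{Curvature monomials on leaves}
For an $l$-system on $B(o,r)$ put
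$$
K=\sum_{a=0}^l\Big(\frac{2\delta_l}r\,g-\Hess f_a-\Hess h_a\Big)\ge0 .
$$
On a leaf $N$, define $m_d$ and $\bar m_d$ by \eqref{eq:m} with $E=TN$. All the forms $\Hess f_a$ and $\Hess h_a$ are then controlled. Restricting the system to a smaller ball increases $m_d$ and $\bar m_d$.

We postpone the proofs of the next two lemmas to Section \ref{sect:lemmas}. The first is an a priori bound, which for $l=0$ and $d=2$ contains Petrunin's theorem \cite{Pe}.

\begin{lemma}\label{lem:bound}
If $N$ is a leaf of an $l$-system on $B(o,r)$ and $d\le2j$, then
$$
\int_{N\cap B(o,r/2)}m_d\le Cr^{n-l-d}.
$$
\end{lemma}

\begin{lemma}\label{lem:vanish}
Let $O\subset X$ be open and $Z\subset X$ closed, with $F=0$ on $O\setminus Z$. Let $\sigma\ge0$ be an integer. Consider $l$-systems on $B(o_i,r_i)\subset M_i$, where $o_i\to o$, $r_i\to r>0$ and $B(o,r)\subset O$. Suppose that their maps $f^i$ converge locally uniformly to $f^\infty$, and that
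\begin{equation}\label{eq:generic}
Z\cap\{f^\infty=0\}\quad\text{is $\calH^{\sigma-l}$-null.}
\end{equation}
Put $N_i=\{f^i=0\}$. If $d\le2j$ and $2\lfloor d/2\rfloor\le n-\sigma$, then
$$
\int_{N_i\cap B(o_i,r')}m_d\to0\qquad\text{for every }r'<r.
$$
\end{lemma}

Every $(l,\eta)$-system has an \emph{associated $0$-system} on the same ball, given by the single function $\frac{\delta_0}{2n\eta}\sum_{a\ge1}(f_a+h_a)$. Its form $K$ satisfies $-C\eta K\le\Hess f_a\le\eta g/r$. In other words, the forms $\eta^{-1}\Hess f_a$ are controlled, on the whole tangent space of $M$, with respect to the associated system. This gain of a factor $\eta$ yields the following.

\begin{lemma}\label{lem:slice}
Consider a $(k,\eta)$-system on $B(o,r)$, with $\eta\le\delta_k$ and leaves $N_y=\{f=y\}$. If $\varphi$ is Lipschitz and supported in $B(o,r/2)$, with $|\varphi|\le1$ and $|d\varphi|\le1/r$, then
$$
\Big|\int\varphi\,d\Lambda_k(M)-\int_{\RR^k}\int_{N_y}\varphi\,d\Lambda_0(N_y)\,dy\Big|\le C\eta r^k .
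$$
\end{lemma}

\begin{proof}
For $0\le a\le k$ let $R_a$ be the curvature tensor of the level sets of $(f_1,\dots,f_a)$, and let $J_a=1+O(\eta)$ be the Jacobian of this map. Put $T_a=\int_M\varphi J_a\tr R_a^j$, with the trace taken along the level sets. By the coarea formula we must estimate $T_0-T_k$.

On each level set of $(f_1,\dots,f_a)$ apply Lemma \ref{lem:sweep} to $f_{a+1}$. Multiply by $\varphi$, integrate by parts, and integrate over the levels. With respect to the associated $0$-system, $\eta^{-1}H$ is controlled. By the Gauss equation, $R_a-R$ and $R_{a+1}-R_a$ are $\eta^2$ times sums of products of two controlled forms. Every term in Lemma \ref{lem:sweep} other than $\tr_LR_a^j$ contains a factor $H$. So Lemmas \ref{lem:control} and \ref{lem:bound} give
\[
|T_a-T_{a+1}|\le C\eta\int_{B(o,r/2)}\bar m_{2j}\le C\eta r^k.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
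Apply Lemma \ref{lem:vanish} with $O=X$, $\sigma=k+2$ and $l=0$. For any $0$-systems on convergent balls it gives
\begin{equation}\label{eq:low}
\int_{B(o_i,r/2)}\bar m_{2j-1}\to0 .
\end{equation}
In particular $\tr R^j-\tr S^j\to0$ in $L^1(M_i)$. By Lemma \ref{lem:bound}, every subsequence of the $\Lambda_k(M_i)$ therefore has a further subsequence converging weakly to a nonnegative measure $\lambda$ with
\begin{equation}\label{eq:growth}
\lambda(B(x,r))\le Cr^k,\qquad x\in X,\quad r\le\tfrac12 .
\end{equation}
We must show that $\lambda=F\calH^k$. We pass to further subsequences freely.

\subsubsection{Points with $k+1$ splitting directions}\label{sect:step1}
\emph{Suppose that $o_i\to o$ and that the balls $B(o_i,r)$ carry $(k+1)$-systems. Then $F$ and $\lambda$ vanish on $B(o,r/2)$.}

We may assume that $f^i\to f^\infty$. Let $q\in B(o,r/2)$ and $q_i\to q$, and choose smoothings $\rho_i$ of $d_{q_i}$ that converge to $d_q$. The locally Lipschitz map $(f^\infty,d_q)$ takes $Z\cap B(o,r)$ to a null set in $\RR^{k+2}$. Choose $(y,t)$ outside this set, with $t>0$ small and $|y-f^\infty(q)|<\frac12\sqrt{\delta_{k+1}}\,t$.

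By Section \ref{sect:limit}(a) and Lemma \ref{lem:top}, for large $i$ the manifold $G_i=\{f^i=y,\ \rho_i\le t\}$ has Euler characteristic $F(q)$. Its dimension $2j-1$ is odd, so
$$
2F(q)=\chi(\partial G_i).
$$
By Lemma \ref{lem:extend}, $\partial G_i$ is covered by boundedly many balls, of radius comparable to $t$, on whose doubles it is a leaf of a $(k+2)$-system. By the choice of $(y,t)$ these leaves satisfy \eqref{eq:generic} with $\sigma=k+2$. By the Gauss equation and Lemma \ref{lem:control}, the Gauss--Bonnet integrand of $\partial G_i$ is at most $C\bar m_{2j-2}$ in absolute value. Lemma \ref{lem:vanish} now gives $\chi(\partial G_i)\to0$. Thus $F(q)=0$.

Having shown this, we may apply Lemma \ref{lem:vanish} again, with $O=B(o,r/2)$, $Z=\emptyset$, $\sigma=l=0$ and $d=2j$. It shows that $\lambda=0$ on $O$.

By Lemma \ref{lem:split}, it follows in particular that $F$ and $\lambda$ vanish outside $\calS^k$.

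\subsubsection{Points with $k$ splitting directions}\label{sect:step2}
\emph{If $T_xX=\RR^k\times Y$ for a cone $Y$, then}
\begin{equation}\label{eq:density}
\lim_{r\to0}\frac{\lambda(B(x,r))}{\omega_kr^k}=F(x).
\end{equation}

Put $\theta=\sqrt{\delta_k}/100$. Let $\psi$ be a smooth function on $\RR^k$ supported in $\{|y|<\theta\}$. Let $\zeta$ be a smooth function equal to $1$ on $[0,\frac1{40}]$ and to $0$ on $[\frac1{20},\infty)$. Fix $0<\eta\le\delta_k$, then a sufficiently small $r$, and let $x_i\to x$. Lemma \ref{lem:split} provides $(k,\eta)$-systems on $B(x_i,r)$. We may assume that $f^i\to f^\infty$, and we choose smoothings $\rho_i\to d_x$. Put
$$
\varphi_i=\psi(f^i/r)\,\zeta(\rho_i/r),\qquad\varphi_\infty=\psi(f^\infty/r)\,\zeta(d_x/r).
$$

For large $i$, $|y|\le\theta r$ and $r/40\le t\le r/20$, Lemma \ref{lem:top} shows that $N_y\cap\{\rho_i\le t\}$ has Euler characteristic $F(x)$. Multiply \eqref{eq:GB} for this domain by $-\psi(y/r)\frac d{dt}\zeta(t/r)$, and integrate in $y$ and $t$. The result is
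\begin{equation}\label{eq:avg}
\int_{\RR^k}\int_{N_y}\varphi_i\,d\Lambda_0(N_y)\,dy=F(x)\,r^k\int\psi+E_i,
\end{equation}
where $E_i$ comes from the boundary terms.

We claim that $E_i\to0$. By the coarea formula, $E_i$ is an integral over the region $\{|f^i|\le\theta r,\ r/40\le\rho_i\le r/20\}$ of $M_i$. By Lemma \ref{lem:extend}, this region is covered by boundedly many balls, of radius comparable to $r$, on whose doubles $(f^i,\rho_i)$ is the map of a $(k+1)$-system. The associated $0$-systems control $\Hess f_a^i$ and $\Hess\rho_i$. So the integrand is bounded by $C(\psi,r)\,\bar m_{2j-1}$, and the claim follows from \eqref{eq:low}.

Combining \eqref{eq:avg} with Lemma \ref{lem:slice} and letting $i\to\infty$, we obtain
\begin{equation}\label{eq:approx}
\Big|r^{-k}\int\varphi_\infty\,d\lambda-F(x)\int\psi\Big|\le C(\psi)\,\eta .
\end{equation}

By \eqref{eq:growth}, the measures $r^{-k}\lambda$ on $(r^{-1}X,x)$ subconverge as $r\to0$ to a measure $\lambda'$ on $\RR^k\times Y$. At any point off the axis $\RR^k\times\{\text{vertex}\}$, the tangent cone of this space splits off $\RR^{k+1}$. By Lemma \ref{lem:split} and Section \ref{sect:step1}, there is then $\tau>0$ such that, for all small $r$, the measure $\lambda$ vanishes on the ball of radius $\tau r$ about a corresponding point of $X$. Hence $\lambda'$ is supported on the axis.

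Letting $r\to0$ and then $\eta\to0$ in \eqref{eq:approx}, we find that $\int\psi\,d\lambda'=F(x)\int\psi$. So on $\{|y|<\theta\}$ every such limit $\lambda'$ is $F(x)$ times Lebesgue measure. Evaluating on the ball of radius $\theta/2$ gives \eqref{eq:density}.

\subsubsection{Conclusion}
The measure $\lambda$ is concentrated on the countably $k$-rectifiable set $\calS^k$. By \eqref{eq:growth} it is absolutely continuous with respect to $\calH^k$. Thus $\lambda=\vartheta\calH^k|_{\calS^k}$ for an integrable $\vartheta\ge0$. Since $\calH^k(\calS^{k-1})=0$, formula \eqref{eq:density} holds $\calH^k$-almost everywhere. By Section \ref{sect:limit}(c), $\vartheta=F$ almost everywhere on $\calS^k$. Finally $F=0$ outside $\calS^k$, so $\lambda=F\calH^k$. \qed

\section{Proofs of Lemmas \ref{lem:bound} and \ref{lem:vanish}}\label{sect:lemmas}

Both lemmas follow from the same two inequalities, one for odd and one for even $d$. Let $N$ be a leaf of an $l$-system on $B(o,r)$, and put $m=\dim N=n-l$. We write $\delta=\delta_l$ and $\eps=\eps_l$. Since $m_d=0$ for $d>m$, we assume $d\le\min(m,2j)$.

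\subsection{An auxiliary metric on the leaves}
In the Gauss equation of $N$, the mixed products $\Hess f_a\Hess f_b$ have coefficients of uncertain sign. To correct this we put
$$
u=\sum_{a=0}^lh_a,\qquad g'=(g+du\otimes du)|_N,\qquad w^2=1+|\nabla^Nu|^2 .
$$
Since $|\nabla^Nu|\le(l+1)\delta$, we have $g\le g'\le2g$ on $N$. Primes will refer to $g'$.

Let $H_0=\Hess u$ and $H_a=\Hess f_a$ for $a\ge1$, all restricted to $TN$. Let $(\Gamma^{ab})$ be the inverse of the Gram matrix of $\nabla f_1,\dots,\nabla f_l$. For any function $v$, the Hessian of $v|_N$ in the induced metric is
$$
\Hess_Nv=\Hess v-\sum_{a,b\ge1}\Gamma^{ab}\langle\nabla v,\nabla f_b\rangle H_a .
$$
In particular $U:=\Hess_Nu=\sum_{a=0}^l\mu_aH_a$, with $\mu_0=1$ and $\mu_a=1+O(\delta)$. Now $(N,g')$ is the graph of $u$ in $N\times\RR$. Hence
\begin{equation}\label{eq:graph}
\begin{gathered}
\Hess'v=\Hess_Nv-w^{-2}\langle\nabla^Nv,\nabla^Nu\rangle\,U,\\
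R'=R+\frac12\sum_{a,b\ge1}\Gamma^{ab}H_aH_b+\frac{U^2}{2w^2}=R+\frac12\sum_{a,b=0}^lA^{ab}H_aH_b ,
\end{gathered}
\end{equation}
where \emph{every} coefficient $A^{ab}$ lies in $[\frac12,3]$. Note that $\Hess'u=U/w^2$.

\begin{lemma}\label{lem:positive}
On $N$ we have
$$
c\,m_d-\frac Cr\,\bar m_{d-1}\le\begin{cases}\tr'R'^{\,e}&\text{if }d=2e,\\-\tr'(R'^{\,e}\Hess'u)&\text{if }d=2e+1.\end{cases}
$$
\end{lemma}

\begin{proof}
The forms $K_0=(l+2)\delta g/r-H_0$ and $K_a=\delta g/r-H_a$, $a\ge1$, are positive semidefinite, and their sum is $K$. Use \eqref{eq:graph} to expand the right side in terms of $S$, the $K_a$ and $g/r$. By Lemma \ref{lem:control}, the terms containing $g/r$ are $O(\bar m_{d-1}/r)$. The other terms are nonnegative. Since $A^{ab}\ge\frac12$ and $\mu_a/w^2\ge\frac12$, their sum is at least $\tr'(S+K^2/4)^e$ in the first case, and at least $\frac12\tr'((S+K^2/4)^eK)$ in the second. Both are at least $c\,m_d$.
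\end{proof}

\subsection{The two inequalities}
If $d$ is odd, apply \eqref{eq:parts} on $(N,g')$ with a cutoff function of $d_o$. Together with Lemmas \ref{lem:positive} and \ref{lem:control}, this gives
\begin{equation}\label{eq:odd}
\int_{N\cap B(o,r/2)}m_d\le\frac Cr\int_{N\cap B(o,3r/4)}\bar m_{d-1}.
\end{equation}

Now let $d$ be even. Let $q\in N\cap B(o,r/2)$ and $0<a<b\le r/20$, and suppose that all points with $a/2\le d_q\le2b$ are $\eps$-regular for $q$. Let $\rho$ be an $\eps$-smoothing of $d_q$. For $a\le t\le b$ put $L_t=N\cap\{\rho=t\}$. On $L_t$ define $\bar m^+_e$ by \eqref{eq:m}, using the subspace $TL_t$, the form $K+3g/t-\Hess\rho$, and the radius $t$. Put
$$
I_e(t)=\int_{L_t}\bar m_e^+ .
$$
By Lemma \ref{lem:extend} and the Bishop--Gromov inequality, the following holds.

\begin{enumerate}
\item[$(*)$] $L_t$ is covered by at most $C$ balls $B(x,\eps|qx|/2)$ with $x\in L_t$. On each doubled ball it is a leaf of an $(l+1)$-system with map $(f,\rho)$. There $\bar m_e^+$ is at most $C$ times the function $\bar m_e$ of that system.
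\end{enumerate}
In particular $|d\rho|'\ge\frac12$ along $L_t$. By \eqref{eq:graph}, $\Hess'\rho$ is controlled on $TL_t$, and $R'-R$ is a sum of products of two controlled forms.

Integrate Lemma \ref{lem:sweep}, for $(N,g')$, over the compact region $N\cap\{a\le\rho\le b\}$. With Lemmas \ref{lem:positive} and \ref{lem:control} we obtain
\begin{equation}\label{eq:even}
\begin{split}
\int_{N\cap\{a\le\rho\le b\}}m_d\le{}&\frac Cr\int_{N\cap B(o,3r/4)}\bar m_{d-1}+CI_{d-1}(a)+CI_{d-1}(b)\\&+C\,\mathbf 1_{m>d}\int_a^bI_d(t)\,dt .
\end{split}
\end{equation}
The last term is absent for $m=d$, because a form of type $(d,d)$ vanishes on $L_t$ in that case.

\subsection{Proof of Lemma \ref{lem:bound}}
We use induction on $d$, and for fixed $d$ downward induction on $l$. By restricting to smaller balls, the inductive hypothesis gives
$$
\frac1r\int_{N\cap B(o,3r/4)}\bar m_{d-1}\le Cr^{m-d}.
$$
For odd $d$ the lemma follows from \eqref{eq:odd}.

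Let $d$ be even. By $(*)$ and induction, $I_e(t)\le Ct^{m-1-e}$ for $e\le d$. So the right side of \eqref{eq:even} is at most $Cr^{m-d}$, independently of $a$ and $b$.

Divide $N\cap B(o,r/2)$ into at most $C$ sets of diameter at most $r/200$, and apply Lemma \ref{lem:cover} to each. For each resulting triple $(q,a_0,s)$, the annulus $\{4a_0<d_q\le s\}$ lies in $\{3a_0<\rho\le2s\}$. If it is nonempty, use \eqref{eq:even} with $b=2s$ and $a\downarrow3a_0$. The boundedly many centres $q$ have measure zero if $m>0$, and contribute at most $C$ if $m=d=0$. \qed

\subsection{Proof of Lemma \ref{lem:vanish}}
We use the same induction, with $O$, $Z$ and $\sigma$ fixed. The condition on $d$ passes to smaller degrees, and \eqref{eq:generic} passes to smaller balls.

Suppose that the assertion fails. By Lemma \ref{lem:bound}, a subsequence of the measures $m_d\vol_{N_i}$ converges weakly to a nonzero measure on $B(o,r)$. Let $q$ be a point of its support, and choose $q_i\in N_i$ with $q_i\to q$. After restricting the systems, which only increases $m_d$, we may assume that $o_i=q_i$ and $r_i=r$. It suffices to find $b>0$ such that
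\begin{equation}\label{eq:goal}
\int_{N_i\cap B(q_i,b/2)}m_d\to0 .
\end{equation}
By induction, $\int_{N_i\cap B(q_i,3r/4)}\bar m_{d-1}\to0$. For odd $d$, \eqref{eq:goal} then follows from \eqref{eq:odd}.

Let $d$ be even. Choose smoothings $\rho_i$ of $d_{q_i}$ that converge to $d_q$. By Section \ref{sect:limit}(a), there is $0<b_0<\min(r/20,t_0(q))$ such that, whenever $0<a<b\le b_0$, inequality \eqref{eq:even} applies for all large $i$.

By Section \ref{sect:limit}(d), for almost every $t\in(0,b_0)$ the set $Z\cap\{f^\infty=0,\ d_q=t\}$ is $\calH^{\sigma-l-1}$-null. Fix such a $t$. Every subsequence has a further subsequence along which the balls in $(*)$ converge, and the $(l+1)$-systems with maps $(f^i,\rho_i-t)$ on these balls satisfy \eqref{eq:generic}. So by induction
\begin{equation}\label{eq:Ito0}
I^i_e(t)\to0\qquad\text{for $e\le d$ and almost every $t\in(0,b_0)$.}
\end{equation}
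Moreover $I_e^i(t)\le Ct^{m-1-e}$ by Lemma \ref{lem:bound}. Choose $a<b$ for which \eqref{eq:Ito0} holds. Then \eqref{eq:even} and dominated convergence give
$$
\int_{N_i\cap\{a\le\rho_i\le b\}}m_d\to0 .
$$
If $m>d$, the integral over $N_i\cap\{\rho_i\le a\}$ is at most $Ca^{m-d}$ by Lemma \ref{lem:bound}. Letting $a\to0$, we obtain \eqref{eq:goal}.

It remains to treat $m=d$, where curvature could concentrate at $q$. In this case $l=n-d\ge\sigma$. Since $f^\infty(q)=0$, condition \eqref{eq:generic} forces $q\notin Z$, and so $F(q)=0$. By Lemma \ref{lem:top}, the manifold $G_i=N_i\cap\{\rho_i\le b\}$ has $\chi(G_i)=0$ for large $i$. Apply \eqref{eq:GB} to $(G_i,g')$. Its boundary term is at most $CI^i_{d-1}(b)$ in absolute value. Lemma \ref{lem:positive} therefore gives
$$
\int_{G_i}m_d\le CI^i_{d-1}(b)+\frac Cr\int_{G_i}\bar m_{d-1}\to0 .
$$
This proves \eqref{eq:goal}. \qed

\section{An application to scalar curvature}\label{sect:scal}

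For $j=1$, the hypothesis on $F$ in Theorem \ref{thm:main} is satisfied by every collapsing sequence.

\begin{theorem}\label{thm:scal}
Let $M_i$ be closed connected Riemannian $n$-manifolds, $n\ge2$, with a common lower bound on sectional curvature. Suppose that they converge to a compact space $X$ with $\dim X<n$, and let $F$ be given by \eqref{eq:F}. Then
$$
\scal\cdot\vol_{M_i}\rightharpoonup4\pi F\,\calH^{n-2}.
$$
\end{theorem}

\begin{proof}
Rescale so that $\sec\ge-1$. Apply Theorem \ref{thm:main} with $j=1$ and $Z=X$, noting that $\Lambda_{n-2}=\frac1{4\pi}\scal\cdot\vol$.
\end{proof}

Recall that $F$ is constant on the strata of $X$. Being $\calH^{n-2}$-integrable, it vanishes on those of dimension greater than $n-2$. Hence
$$
\lim_{i\to\infty}\int_{M_i}\scal=4\pi\sum_{\dim\Sigma=n-2}F(\Sigma)\,\calH^{n-2}(\Sigma).
$$
These are the limits predicted in \cite{Al} for $\dim X=n-2$ and $\dim X=n-1$. Together with the noncollapsed case \cite{LP}, this proves \eqref{eq:conj} for $k=n-2$.

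For example, thin convex surfaces of revolution collapse to a segment, with $F=1$ at the endpoints and $F=0$ elsewhere. The theorem places scalar curvature $4\pi$ at each end. Flat Klein bottles collapse to the same segment with $F=0$.

\begin{corollary}
In the situation of Theorem \ref{thm:scal}, $\int_{M_i}|R|\to0$ if and only if $F=0$ almost everywhere with respect to $\calH^{n-2}$.
\end{corollary}

\begin{proof}
If $\sec\ge-1$, then $c|\scal|\le|R|\le C(\scal+n^2)$. Moreover $\vol M_i\to0$ by \eqref{eq:low}. Since $F\ge0$ almost everywhere, the assertion follows from Theorem \ref{thm:scal}.
\end{proof}

\begin{remark}
When $Z=X$, the existence of the limit \eqref{eq:F} need not be assumed. Take any subsequence along which the measures $\Lambda_k(M_i)$ converge. With $Z=X$ the proof of Lemma \ref{lem:vanish} never uses $F$, since \eqref{eq:generic} excludes its last case. Section \ref{sect:step1} then shows that the limit \eqref{eq:F} exists and is zero on the balls considered there. In Section \ref{sect:step2}, the estimate \eqref{eq:approx} holds for large $i$ with the integer $\chi(B(x_i,t))$ in place of $F(x)$, so this integer is eventually constant. Thus $F$ exists outside the $\calH^k$-null set $\calS^{k-1}$, which is all that Theorem \ref{thm:scal} requires.
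\end{remark}

\end{document}
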